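# Solving Markov Decision Processes in $O(m^{6.38})$ Operations for Every Discount Factor

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the exact solution of Markov decision processes (MDPs) with $n$ states and $m$ actions. The goal is a number of arithmetic operations that is independent of costs, transition probabilities and discount factors. To our knowledge, the only polynomial bounds of this kind follow from the 2026 results on general linear programming, and the best of them is $O(mn^2+n^{50})$.

We give a direct deterministic algorithm with $O(m^{6.38})$ operations. A randomized variant needs $O(mn^2+n^{15})$ operations in expectation. The results cover all discounted and all transient MDPs. For rational data they extend to average-cost and Blackwell optimal policies.

Our approach resembles the split network and default hierarchy that Hoefer, Huth and Wilhelmi introduced for claims trading in financial networks. We split the terminal state into a source and a sink, and search over the assets of the source.

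## 1 Introduction

Markov decision processes are the standard model for sequential decisions under uncertainty. Linear programming finds an optimal policy in polynomial time, but the classical bounds grow with the encoding length of the data. Whether this dependence can be avoided was a central question of the area for decades [13, 17].

The difficulty comes from rare events. When the discount factor is close to 1, two policies can use the same action at frequencies that differ by an arbitrarily large factor. An almost optimal solution then says little about which actions are optimal.

The existence of a strongly polynomial algorithm follows from the recent solution of Smale's ninth problem [15], and we do not claim it as new. The best bound we know of for general linear programs [19] gives $O(mn^2+n^{50})$ operations for MDPs. This leaves the problem of finding a strongly polynomial algorithm of low degree, as is known for fixed discount factors and for deterministic transitions. We give such an algorithm, without using [15, 19].

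Our method resembles a technique for financial networks with proportional payments [7]. To optimize a claims trade, Hoefer, Huth and Wilhelmi [11] split a bank into a source and a sink, and use the assets of the source as a single parameter. Their *default hierarchy* divides the range of this parameter into intervals. On each interval the solvent banks are fixed, payments are linear, and the problem reduces to linear programs. An MDP has a similar structure, because every action distributes its flow in fixed proportions.

**Contribution and Outline.** Our main result is Theorem 11: an optimal policy of a transient MDP can be computed deterministically with $O(m^{6.38})$ operations. With a bounded number of actions per state, this lowers the exponent from 50 to 6.38. For processes with many actions, Corollary 12 gives the expected bound $O(mn^2+n^{15})$.

The algorithm maintains upper bounds on the optimal reduced costs. In Section 2 we turn these bounds into liabilities of a split network whose source has assets $\lambda$. In Section 3 we estimate the largest possible payment of every action, by making the actions solvent one at a time. The estimates are within a factor $2^{O(m\log m)}$ for all transition probabilities, and they are piecewise linear in $\lambda$. They scale the optimality conditions so that $O(m\log m)$ bits of precision suffice to test an asset level.

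In contrast to [11], we have no polynomial bound on the number of linear pieces. In Section 4 we therefore locate one critical level by parametric search. In Section 5 we show that $m+1$ searches either find an optimal policy or make one more upper bound approximately tight. The algorithm does not need to know which one. Section 6 contains extensions.

**Related Work.** Ye [24, 25] gave strongly polynomial bounds for a fixed discount factor; see [9, 10] for later improvements. All of these bounds grow as the discount factor tends to 1. For deterministic transitions, strongly polynomial algorithms are known for arbitrary discounts [12, 17]. Policy iteration is not polynomial in general [8, 26].

Tardos [20] and Vavasis and Ye [22] solve linear programs in time that depends only on the constraint matrix. Interior point methods are strongly polynomial when the central path has small straight line complexity [2, 6], which can be exponential for general programs [1].

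We use several earlier ideas. Scaling by coordinatewise maxima is related to the max central path of [2]. Counting variables whose magnitude has become final is in the spirit of [22]. Our merge rule resembles the contraction of abundant arcs in minimum-cost flow algorithms [16]. Parametric search is due to Megiddo [14].

## 2 Model and Preliminaries

### 2.1 Decision Processes and Split Networks

**Process Model.** There is a set $V$ of $n$ states, a terminal state $0\notin V$, and a set $A$ of $m\ge2$ actions. Action $a$ has an owner $o(a)\in V$, a cost $c_a\in\mathbb R$, and a distribution $p_a$ on $V\cup\{0\}$. The set $A_i$ of actions owned by state $i$ is nonempty, so $n\le m$.

A *policy* $\pi$ selects one action per state. The process is *transient* if every policy reaches $0$ with probability 1 from every state. We assume this throughout. A process with discount factors $\gamma_a<1$ becomes transient when we multiply $p_a$ by $\gamma_a$ and terminate with probability $1-\gamma_a$. Let $v^\pi_i$ be the expected total cost of $\pi$ from state $i$. A policy is *optimal* if it minimizes all these values.

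Let $M$ be the $n\times m$ matrix with $M_{ia}=[o(a)=i]-p_{ai}$, and let $b=(1/n,\dots,1/n)$. The associated linear program and its space of reduced costs are
$$\min\{c\cdot x \mid Mx=b,\ x\ge0\},\qquad W=\{c-M^\top v\mid v\in\mathbb R^V\}.$$

The following facts are classical [18, 23]. Every policy $\pi$ is a feasible basis. Its basic solution $x^\pi$ counts the expected uses of each action from a uniformly random start. The vector $s^\pi=c-M^\top v^\pi$ vanishes on $\pi$. An optimal policy exists, and $\pi$ is optimal if and only if $s^\pi\ge0$.

We fix an optimal policy and write $x^*,v^*,s^*$ for its vectors. Thus $s^*\ge0$ and $x^*\cdot s^*=0$. A vector $\kappa>0$ with $\kappa\ge s^*$ is a *valid bound*.

**Model of Computation.** We count additions, subtractions, multiplications, divisions and comparisons. The notation $\tilde O$ hides factors polylogarithmic in $m$. We use matrix multiplication with exponent below $2.375$, and one black box.

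**Theorem 1** (van den Brand [4])**.** *Let $\min\{g\cdot y\mid Ny=f,\ y\ge0\}$ be a feasible program with $d$ variables and no redundant constraints, and let $\|y\|_1\le R_0$ for all feasible $y$. For $\tau\in(0,1]$, a deterministic algorithm with $O(d^{2.375}\log(d/\tau))$ operations finds $y\ge0$ with*
$$g\cdot y\le \mathrm{OPT}+\tau\|g\|_\infty R_0,\qquad \|Ny-f\|_1\le\tau\Big(R_0\sum_{i,j}|N_{ij}|+\|f\|_1\Big).$$

We charge each call at this cost, with the conventions of [4]. Whatever the input, our calls have $O(m)$ variables and coefficients of $O(m\log m)$ bits. Hence any exact polynomial-time LP algorithm can be substituted, which gives strong polynomiality in the strict Turing sense. With Vaidya's algorithm [21], for example, the total becomes $\tilde O(m^8)$.

**Split Network.** We let state $0$ act both as a sink, which collects the terminating flow, and as a source. The source owns an extra action $a_0$ with distribution $b$. A *circulation* is a pair $(x,\zeta)\ge0$ with $Mx=\zeta b$, where $\zeta$ is the payment of $a_0$. Equivalently, each action $a$ sends $x_ap_{aj}$ from $o(a)$ to $j$, and flow is conserved at every node of $V\cup\{0\}$.

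Let $p_{\min}$ be the smallest positive transition probability of an action in $A$, and let $R=n/p_{\min}^{\,n}$. Given a valid bound $\kappa$, a set $C\subseteq A$ and an *asset level* $\lambda>0$, we define the *liabilities*
$$\ell_a=1/\kappa_a\quad(a\in C),\qquad \ell_a=R\lambda\quad(a\in A\setminus C),\qquad \ell_{a_0}=\lambda. \tag{1}$$
A circulation is *admissible at $\lambda$* if no action pays more than its liability.

Intuitively, $C$ expresses the hypothesis that $s^*$ is negligible outside $C$. While this is true, every admissible circulation has small $x\cdot s^*$. A large payment $x_a$ then proves that $s^*_a$ is small.

**Example.** Take one state with two actions. Action 1 terminates at once, and action 2 terminates with a small probability $q$. Circulations satisfy $x_1+qx_2=\zeta$. For $C=\{2\}$ and $\kappa_2=1$, the largest admissible payments are $\lambda$ and $\min\{\lambda/q,1\}$. Action 2 can pay its liability in full from the breakpoint $\lambda=q$ on. No circulation attains both maxima, but one attains both within a factor 2. ∎

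### 2.2 Structural Preliminaries

**Proposition 2.**

1. *Every policy satisfies $\sum_a x^\pi_a\le R$ and $\sum_{a\in A_i}x^\pi_a\ge1/n$ for all $i$. The vector with all entries $1+(2R+1)\|c\|_\infty$ is a valid bound.*
2. *If $Mx=\zeta b$ and $s\in W$, then $x\cdot s-x\cdot s^*=\zeta\,x^*\cdot s$.*
3. *If $\pi$ is not optimal and $\Delta_\pi=-\min_a s^\pi_a$, then $x^\pi\cdot s^*\ge\Delta_\pi/n>0$.*
4. *The set $Z=\{(x,s)\mid Mx=b,\ s\in W,\ x\cdot s=0\}$ is an affine space and contains $(x^*,s^*)$.*

*Proof.* (1) From any state, a policy terminates within $n$ steps with probability at least $p_{\min}^n$. The expected number of steps is therefore at most $R$. This gives $|v_i^*|\le R\|c\|_\infty$ and the bound on $s^*$. Each state is the start with probability $1/n$.

(2) The vector $x-\zeta x^*$ lies in the kernel of $M$, and $s-s^*$ lies in the image of $M^\top$. Their product is zero. Expand it and use $x^*\cdot s^*=0$.

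(3) Let $\pi'$ arise from $\pi$ by switching to an action $a$ with $s^\pi_a=-\Delta_\pi$. Apply (2) with $s=s^\pi$ to both $x^\pi$ and $x^{\pi'}$. Since $x^\pi\cdot s^\pi=0$, we get
$$x^\pi\cdot s^*=x^{\pi'}\cdot s^*-x^{\pi'}\cdot s^\pi\ge\Delta_\pi x^{\pi'}_a\ge\Delta_\pi/n.$$

(4) Fix a policy $\pi$. If $Mx=b$ and $s\in W$, then $(x-x^\pi)\cdot(s-c)=0$. So $x\cdot s=0$ is equivalent to the linear equation $c\cdot x+x^\pi\cdot s=c\cdot x^\pi$. ∎

Our subroutines branch on comparisons that involve liabilities or scaling factors. When the two sides are equal, we allow either of the answers "$\le$" and "$\ge$". Any resulting execution is a *run*, and all guarantees hold for every run. This will let us pass to the endpoints of an interval of asset levels.

A *box* with *scale* $\rho\in\mathbb R^{2m}_{>0}$ is a set $\{\xi\mid \underline h_j\le\xi_j/\rho_j\le\overline h_j\text{ for all }j\}$. Its *$\varepsilon$-enlargement* has the bounds $\underline h_j-\varepsilon$ and $\overline h_j+\varepsilon$.

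**Lemma 3.** *Let the bounds of a box $B$ and the number $\varepsilon>0$ be rationals with $O(m\log m)$ bits. With $\tilde O(m^{3.375})$ operations we can correctly report one of the following:*

- empty: *$Z$ does not meet $B$;*
- close: *$Z$ meets the $\varepsilon$-enlargement of $B$.*

*The scale is accessed only in $O(m\log m)$ batches of $O(m^2)$ comparisons. Each compares a constant multiple of some $\rho_j$ with a constant, or with a constant multiple of some $\rho_k$. These constants depend on $\rho$ only through earlier answers.*

*Proof.* Let $d=2m$, and write $Z=\{\xi\mid N\xi=f\}$ with independent rows. Process the rows in order. In row $i$, choose a column $j(i)$ that maximizes $|N_{ij}|\rho_j$, and eliminate this column from all later rows. In the variables $y_j=\xi_j/\rho_j$, the resulting system is $\hat Ny=\hat f$, where
$$\hat N_{ij}=\frac{N_{ij}\rho_j}{N_{i,j(i)}\rho_{j(i)}},\qquad \hat f_i=\frac{f_i}{N_{i,j(i)}\rho_{j(i)}}.$$
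All entries of $\hat N$ lie in $[-1,1]$. The pivot columns form a triangular matrix with unit diagonal.

Let $H\ge1$ be an integer with $O(m\log m)$ bits that bounds all $|\underline h_j|$ and $|\overline h_j|$. If a comparison shows $|\hat f_i|\ge2dH$ for some $i$, we report *empty*. Otherwise let $\theta=\varepsilon/2^{d+2}$. By simultaneous bisection, we round all entries of $\hat N$ and $\hat f$ to dyadic rationals with error at most $\theta/(2d^2H)$. For every $y\in[\underline h,\overline h]$, this changes the residual $\|\hat Ny-\hat f\|_1$ by at most $\theta$.

Next we find $y\in[\underline h,\overline h]$ whose rounded residual is within $\theta$ of the minimum. To apply Theorem 1, shift the variables and add slack variables for the upper bounds. Split each residual into two nonnegative parts, and bound the sum of all parts by a sufficiently large number with $O(m\log m)$ bits. Accuracy $\tau=2^{-O(m\log m)}$, followed by clipping to the bounds, gives the required $y$.

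If the rounded residual of $y$ exceeds $2\theta$, we report *empty*. This is correct, because a point of $Z\cap B$ would have rounded residual at most $\theta$. Otherwise the true residual is at most $3\theta$. Back substitution removes it by changing each pivot coordinate by at most $2^d\cdot3\theta\le\varepsilon$, so we report *close*.

Elimination and bisection take $\tilde O(m^3)$ operations. Each pivot is found by a tournament with $O(\log m)$ batches, and bisection takes $O(m\log m)$ batches. The entries of $\hat N$ and $\hat f$ need not be formed, since each comparison can be multiplied by its denominator. ∎

## 3 Payments in the Split Network

In this section and the next, we fix a valid bound $\kappa$ and a set $C\subseteq A$. We use the constants
$$D=(m+1)(n+1),\quad K=3^{m+1}D^n,\quad \Gamma=6mK^4,\quad \delta=\frac1{3(m+1)\Gamma},\quad \varepsilon=\frac{\delta}{16mK^2}.$$
Each of them has $O(m\log m)$ bits.

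### 3.1 Computing a Solvency Hierarchy

**Definition 4.** A vector $w\in\mathbb R^A_{>0}$ is a *payment profile at $\lambda$* if

- (P1) $w_a\le\ell_a$ for all $a\in A$,
- (P2) every admissible circulation $(x,\zeta)$ satisfies $x\le Kw$, and
- (P3) some admissible circulation $(z,\zeta)$ satisfies $z\ge w/K$.

We construct a profile along a growing chain of solvent actions. Once an action can pay its liability in full, its flow can be varied to carry other payments in either direction. We model this by replacing the action with two-way credit lines.

**Proposition 5.** *A payment profile at $\lambda$ can be computed with $O(m^{3.375})$ operations.*

*Proof.* We work with more general networks. Such a network has nodes, *open* actions with positive liabilities, and undirected *lines* with positive limits. Parallel lines are allowed. A *flow* assigns a payment $x_a\in[0,\ell_a]$ to each open action and a signed amount to each line. The amounts are bounded in absolute value by the limits, and flow is conserved at every node.

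Initially the nodes are $V\cup\{0\}$, all actions in $A\cup\{a_0\}$ are open, and there are no lines. The flows are then the admissible circulations. The network is strongly connected, where lines count in both directions, and the two rules below preserve this. We apply them until no action is open.

**Merge rule.** Suppose some node $i$ owns no open action. By strong connectivity, a line joins $i$ to another node. Let $\{i,j\}$ be such a line with the largest limit $u$. For every open $a$ with $p_{ai}>0$, set
$$\ell_a\leftarrow\min\{\ell_a,\ u/p_{ai}\}.$$
Identify $i$ with $j$, add the corresponding transition probabilities, and delete the lines that become loops.

**Solvency rule.** Otherwise, choose one open action at every node, and take a closed communicating class of the resulting Markov chain. Its stationary measure gives a circulation $y$ on the chosen actions. Scale it so that $y\le\ell$ and $y_e=\ell_e$ for some action $e$. Declare $e$ *solvent* and set $w_e=\ell_e$. Remove $e$, and add a line $\{o(e),j\}$ with limit $\ell_ep_{ej}$ for every $j\ne o(e)$ with $p_{ej}>0$.

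There are $m+1$ solvency steps and at most $n$ merges. At all times, the number of open actions plus the number of lines is at most $D$. Liabilities stay positive and never increase, which proves $w>0$ and (P1).

*Proof of (P2).* We carry a flow forward through the steps. In a solvency step, we move the amounts $x_ep_{ej}$ to the new lines.

In a merge step, everything that enters $i$ through actions leaves through lines. Hence $x_ap_{ai}\le Du$ for all open $a$, and dividing the flow by $D$ gives a flow in the new network. When $e$ becomes solvent, its original payment $x_e$ therefore satisfies $x_e/D^n\le w_e$.

*Proof of (P3).* We start from the zero flow in the final network and undo the steps.

To undo a merge, put zero on the deleted lines. Conservation can fail only at $i$ and $j$, by opposite amounts. Every open action and every line contributes at most $u$ in absolute value to the imbalance at $i$. We route this imbalance, which is at most $Du$, over the chosen line $\{i,j\}$. Dividing by $D$ gives a flow in the earlier network.

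To undo a solvency step, consider a new line $\{o(e),j\}$. Start a walk at $j$ that follows the chosen actions until it first reaches $o(e)$. Let $y^j$ be its vector of expected action counts, multiplied by $\ell_ep_{ej}$. Then $y^j\ge0$ transports $\ell_ep_{ej}$ units from $j$ to $o(e)$ and does not use $e$. Moreover,
$$y=\ell_e\mathbf 1_e+\sum_j y^j,$$
because both sides are stationary on the same communicating class and agree on $e$.

Suppose the current flow has payments $x$ and sends $t_j\ell_ep_{ej}$ from $j$ to $o(e)$ on the new line, where $|t_j|\le1$. Set $x_e=0$, remove the new lines, and use the payments
$$x'=x+y+\sum_j t_jy^j.$$
Conservation still holds. We have $x'_e=w_e$ and $x\le x'\le x+2y\le3\ell$. Dividing by 3 gives a flow in the earlier network.

Thus each action $e$ is restored with payment $w_e$, and afterwards its payment is reduced only by the divisions. Their product is at most $3^{m+1}D^n=K$. This proves (P3).

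A stationary measure is found by inverting a nonsingular M-matrix of order at most $n$, with $O(n^{2.375})$ operations. The remaining work is $O(m^2)$ per step. ∎

The construction has the piecewise linearity that makes the default hierarchy of [11] useful.

**Observation 6.** *In a run, every liability and every limit is one of the numbers in (1), times $O(m)$ factors that are sums of transition probabilities or their reciprocals. Hence it has the form $\alpha$ or $\alpha\lambda$, where $\alpha$ depends on $\lambda$ only through earlier answers. All comparisons that involve $\lambda$ are between constant multiples of such numbers. They can be arranged in $O(m\log m)$ batches of size $O(m^2)$.*

Indeed, each step contributes at most one factor, and the stationary measure before scaling does not involve the liabilities. Maxima and minima are found by tournaments.

### 3.2 Testing an Asset Level

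Let $T(\lambda)=\lambda\sum_{a\in C}\kappa_ax^*_a$. We call $\lambda$ *safe* if

- $T(\lambda)\le1$, and
- every circulation $(x,\zeta)$ that is admissible at $\lambda$ satisfies $x\cdot s^*\le3mK^3$.

Safety does not depend on a choice of profile.

Given a profile $w$ at $\lambda$, we set $\sigma_a=\kappa_a$ for $a\in C$ and $\sigma_a=1/w_a$ otherwise. By (P1), $\sigma_aw_a\le1$ for all $a$. We consider the following boxes in the variables $(x,s)$, all with scale $(w/\lambda,\sigma)$:
$$\begin{aligned}
B_\bot&:\quad 0\le\lambda x\le Kw,\quad 0\le s\le\sigma;\\
B_a&:\quad \text{the constraints of }B_\bot,\text{ and } s_a\ge\kappa_a/\Gamma\qquad(a\in C);\\
B_{\rm all}&:\quad \text{the $\varepsilon$-enlargement of }B_\bot,\text{ and } s_a\ge2\delta\kappa_a\text{ for all }a\in C.
\end{aligned}$$
The *test at $\lambda$* computes a profile by Proposition 5 and applies Lemma 3 to $B_{\rm all}$. It *accepts* on the answer *close* and *rejects* on the answer *empty*.

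**Lemma 7.** *If some run of the test at $\lambda$ accepts, then $\lambda$ is safe.*

*Proof.* Since $\varepsilon\le\delta\le1/2$, acceptance gives a point $(x,s)\in Z$ with
$$\lambda x\ge-2\varepsilon w,\qquad -2\varepsilon\sigma\le s\le2\sigma,\qquad s_a\ge\delta\kappa_a\quad(a\in C).$$
Write $T=T(\lambda)$, $t=\max\{1,T\}$ and $Y=w\cdot s^*$.

By Proposition 2(1), the circulation $(\lambda x^*/t,\lambda/t)$ is admissible. So (P2) gives $\lambda x^*\le tKw$. Summing separately over $C$ and its complement, we obtain
$$\lambda x^*\cdot s\ \ge\ \delta T-2\varepsilon mKt. \tag{2}$$
Proposition 2(2) and $x\cdot s=0$ give
$$\lambda x^*\cdot s=-\lambda x\cdot s^*\le2\varepsilon Y. \tag{3}$$

Let $(z,\zeta)$ be the circulation from (P3). Then $\zeta\le\lambda$. By (P2) we have $z\le Kw$, and so $z\cdot s\le2mK$. Proposition 2(2) and inequality (2) yield
$$Y\le K\,z\cdot s^*=K\,(z\cdot s-\zeta\,x^*\cdot s)\le K\,(2mK+2\varepsilon mKt)\le3mK^2t. \tag{4}$$

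Combining (2), (3) and (4) gives $\delta T\le8\varepsilon mK^2t=\delta t/2$. Hence $T\le t/2$, which forces $t=1$ and $T\le1$. By (P2) and (4), every admissible circulation $(x',\zeta')$ now satisfies $x'\cdot s^*\le KY\le3mK^3$. ∎

An element $a\in C\cup\{\bot\}$ is a *witness* for $(\lambda,w)$ if $Z\cap B_a=\emptyset$.

**Lemma 8.** *Given a rejecting run with profile $w$, a witness can be found with at most $m+1$ applications of Lemma 3.*

*Proof.* Apply Lemma 3 to $B_a$ for every $a\in C\cup\{\bot\}$. Suppose all answers are *close*, and take the average of the $|C|+1$ corresponding points. It lies in the affine space $Z$ and in the $\varepsilon$-enlargement of $B_\bot$. For each $a\in C$ it satisfies
$$\frac{s_a}{\kappa_a}\ge\frac1{(|C|+1)\Gamma}-\varepsilon\ge3\delta-\varepsilon\ge2\delta.$$
So it lies in $B_{\rm all}$, which contradicts rejection. ∎

## 4 Critical Asset Levels

A safe level gives new upper bounds on $s^*$. A witness shows that $(x^*,s^*)$ lies outside a certain box. We need both at the same level. A triple $(\lambda,w,a)$ is *critical* if $\lambda$ is safe, $w$ is a profile at $\lambda$, and $a$ is a witness for $(\lambda,w)$.

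**Lemma 9.** *Every critical triple $(\lambda,w,a)$ has the following properties.*

1. *$s^*_e\le\Gamma/(2w_e)$ for all $e\in A$.*
2. *If $a=\bot$ or $s^*_a\ge\kappa_a/\Gamma$, then some $e\in A\setminus C$ has $s^*_e>1/w_e$.*

*Proof.* By (P3) and safety, $w\cdot s^*\le3mK^4=\Gamma/2$. All terms of this sum are nonnegative, which proves (1).

For (2), note that $(x^*,s^*)\in Z$, so this point is not in $B_a$. Since $T(\lambda)\le1$, the circulation $(\lambda x^*,\lambda)$ is admissible, and $0\le\lambda x^*\le Kw$. We also have $s^*\ge0$, and $s^*_e\le\kappa_e=\sigma_e$ for $e\in C$. If $a\ne\bot$, the additional constraint of $B_a$ holds by assumption. The violated constraint must therefore be $s^*_e\le1/w_e$ for some $e\notin C$. ∎

**Proposition 10.** *Suppose that $A_i\subseteq C$ for some state $i$, or that we are given a non-optimal policy $\pi$ that uses no action of $C$. Then a critical triple can be computed with $\tilde O(m^{4.375})$ operations.*

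*Proof.* **Initial interval.** Let $\lambda^-=1/(R\max_a\kappa_a)$. Then $T(\lambda^-)\le1$, and every admissible circulation has $x_as^*_a\le\ell_a\kappa_a\le1$ for all $a$. So $\lambda^-$ is safe.

If $A_i\subseteq C$, let $\lambda^+=2n/\min_a\kappa_a$. By Proposition 2(1), $T(\lambda)\ge2$ for all $\lambda\ge\lambda^+$.

Otherwise let $\lambda^+=n\Gamma/\Delta_\pi$. The circulation $(\lambda x^\pi,\lambda)$ is admissible at $\lambda$. By Proposition 2(3), $\lambda x^\pi\cdot s^*\ge\Gamma>3mK^3$ for all $\lambda\ge\lambda^+$.

In both cases no $\lambda\ge\lambda^+$ is safe. Hence $\lambda^-<\lambda^+$, and by Lemma 7 the test at $\lambda^+$ rejects.

**Shrinking the interval.** We maintain that $\lambda^-$ is safe and that we have stored a rejecting run at $\lambda^+$. Following Megiddo [14], we execute the test with $\lambda$ as a symbol.

By Observation 6, the entries of the scale $(w/\lambda,\sigma)$ have the form $\alpha$ or $\alpha/\lambda$. Together with Lemma 3, this shows that each comparison involving $\lambda$ is between terms $\alpha\lambda^k$ and $\alpha'\lambda^{k'}$ with $|k-k'|\le1$. Its answer changes at no more than one positive breakpoint, which is found by a division.

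For each batch, we repeat the following while one of its breakpoints lies in $(\lambda^-,\lambda^+)$. We run the test at the median of these breakpoints. If it accepts, the median is safe by Lemma 7 and becomes $\lambda^-$. If it rejects, the median becomes $\lambda^+$ and we store the run.

After $O(\log m)$ tests, every comparison in the batch has an answer that is correct on the whole closed interval $[\lambda^-,\lambda^+]$. We continue the symbolic execution with these answers. The search does not require the test to be monotone in $\lambda$.

**The final interval.** At the end, the recorded answers form a run at every $\lambda\in[\lambda^-,\lambda^+]$. The verdict is determined by the answers, so it is the same for all these runs.

If the verdict is acceptance, then $\lambda^+$ is safe by Lemma 7, and we have also stored a rejecting run at $\lambda^+$. If it is rejection, we have a rejecting run at the safe level $\lambda^-$. In either case we take the profile of the rejecting run and find a witness by Lemma 8.

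There are $O(m\log m)$ batches, and thus $O(m\log^2m)$ tests. Each takes $\tilde O(m^{3.375})$ operations. ∎

## 5 Optimal Policies

**Theorem 11.** *There is a deterministic algorithm that computes an optimal policy of a transient MDP with $m$ actions using $O(m^{6.38})$ operations. It makes $\tilde O(m^3)$ calls to Theorem 1, each on a program whose encoding length is polynomial in $m$. For rational input, all numbers outside these calls have length polynomial in the input length.*

To control lengths, we use a rounding function. If $|\log_2t|\le2^{m^2}$, let $\operatorname{rd}(t)$ be the largest power of two that is at most $t$. Otherwise let $\operatorname{rd}(t)=t$. In both cases $t/2\le\operatorname{rd}(t)\le t$.

To compute it, we square 2 repeatedly until the result exceeds $\max\{t,1/t\}$ or $m^2$ squarings are done. A binary search on the exponent then finds the power. This takes $O(m^2)$ operations, and the powers have length $O(1+|\log t|)$.

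> **Algorithm 1: Computing an optimal policy**
>
> 1. Set $\kappa_e\leftarrow1+(2R+1)\|c\|_\infty$ for all $e\in A$.
> 2. Start a *phase*: set $C\leftarrow A$ and $\kappa'\leftarrow\kappa$.
> 3. If every state has an action outside $C$, choose a policy $\pi$ that avoids $C$. If $s^\pi\ge0$, return $\pi$.
> 4. Compute a critical triple $(\lambda,w,a)$ for $\kappa$ and $C$.
> 5. Set $\kappa'_e\leftarrow\min\{\kappa'_e,\operatorname{rd}(\Gamma/w_e)\}$ for all $e\in A$.
> 6. If $a\ne\bot$, remove $a$ from $C$ and go to line 3. Otherwise set $\kappa\leftarrow\kappa'$ and go to line 2.

*Proof of Theorem 11.* **Correctness.** The initial bound is valid by Proposition 2(1). Line 5 preserves validity by Lemma 9(1). Whenever line 4 is reached, the hypothesis of Proposition 10 holds. A returned policy has passed the optimality test in line 3.

**Number of phases.** Call an action $e$ *tight* for a valid bound $\kappa$ if $s^*_e\ge\kappa_e/\Gamma$. The bounds never increase, so a tight action stays tight. We claim that every phase that does not return creates a new tight action.

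Let $S$ be the set of tight actions at the start of the phase. The last witness of the phase is $\bot$. So there is a first iteration whose witness lies in $S\cup\{\bot\}$. No action of $S$ was removed before it, and hence $S\subseteq C$ in this iteration.

By Lemma 9(2), some $e\notin C$ has $s^*_e>1/w_e$. In particular, $e\notin S$. After line 5 we have
$$\kappa'_e\le\Gamma/w_e<\Gamma s^*_e.$$
Thus $e$ is tight from the next phase on, which proves the claim.

There are at most $m+1$ phases, and each has at most $m+1$ iterations. Line 4 dominates the cost of an iteration. By Proposition 10, the total is $\tilde O(m^{6.375})\subseteq O(m^{6.38})$ operations, with $\tilde O(m^3)$ calls to Theorem 1.

**Length of the numbers.** Let $L\ge m$ be the input length, and let $L_\kappa$ be the largest length of an entry of $\kappa$ in the current phase. The vector $\kappa$ is fixed during the phase.

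Stationary measures, reduced costs of policies and the entries arising in elimination are ratios of minors of matrices built from the input. Liabilities and limits are the products described in Observation 6. Every tested level is an initial endpoint or a breakpoint of the symbolic run, and the coefficients of that run do not contain previously tested levels. Hence all numbers in the phase have length at most $m^{O(1)}(L+L_\kappa)$.

Next we bound magnitudes. Let $E=\max_e|\log\kappa_e|$. The definitions of $\lambda^-$ and $\lambda^+$ show that all liabilities in (1) have logarithms of absolute value at most $E+\operatorname{poly}(L)$. By Observation 6, the same holds for the numbers $\Gamma/w_e$. So $E$ grows by at most $\operatorname{poly}(L)$ per phase, and every argument $t$ of $\operatorname{rd}$ satisfies $|\log t|\le\operatorname{poly}(L)$.

If every call to $\operatorname{rd}$ returns a power of two, it follows that $L_\kappa\le\operatorname{poly}(L)$ throughout. Otherwise some argument has $|\log_2t|>2^{m^2}$, so $2^{m^2}\le\operatorname{poly}(L)$. Applying the bound for one phase $m+1$ times then gives lengths at most $m^{O(m)}\operatorname{poly}(L)$, which is again polynomial in $L$. ∎

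## 6 Extensions and Open Problems

**Many Actions.** When $m$ is much larger than $n$, the bound $O(mn^2+n^{50})$ is smaller than that of Theorem 11. Random sampling removes this exception.

**Corollary 12.** *An optimal policy of a transient MDP can be computed with $O(mn^2+n^{15})$ operations in expectation.*

*Proof.* Clarkson's algorithm [5] solves a linear program with $n$ variables and $m$ constraints with an expected number of $O(mn^2+n^4\sqrt m\log m)$ operations, plus an expected number of $O(n^2\log m)$ subproblems with $O(n^2)$ constraints.

We apply it to $\max\{b\cdot v\mid M^\top v\le c\}$, and include the constraints of one fixed policy in every subproblem. Each subproblem is then a transient MDP with $O(n^2)$ actions, and its value vector is the unique optimum. By Theorem 11, the subproblems cost $O(n^{14.76}\log m)$ operations in total.

For $m\le n^{20}$, all terms other than $mn^2$ are $O(n^{15})$. For larger $m$, the term $mn^2$ dominates. Finally, any policy made of actions with $s^*_a=0$ is optimal. ∎

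**Average Costs.** Consider an MDP without a terminal state. A policy is *Blackwell optimal* if it is optimal for all discount factors sufficiently close to 1. Such a policy also minimizes the long-run average cost from every state [18]. Our bounds do not depend on the discount factor, so a standard reduction applies (cf. [3]).

**Corollary 13.** *Suppose we are given an integer $Q\ge1$ such that all transition probabilities are multiples of $1/Q$ and all costs are integers of absolute value at most $Q$. Then a Blackwell optimal policy can be computed within the bounds of Theorem 11 and Corollary 12.*

*Proof.* Write the discount factor as $1-t$. By Cramer's rule, each reduced cost $s^\pi_a$ has the sign of an integer polynomial in $t$. This polynomial is a determinant of order $n+1$, and the absolute values of its coefficients sum to at most $H=(n+1)!\,(2Q)^{n+1}$.

If the polynomial is nonzero, its lowest-order term determines its sign on $(0,1/(H+1)]$. Hence a policy that is optimal for $t=1/(H+1)$ is optimal for all smaller $t>0$. This value of $t$ has polynomial length and is computed with $O(n)$ operations. ∎

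**Open Problems.** Our exponent results from $O(m^2)$ searches, $\tilde O(m)$ tests per search, and $\tilde O(m)$ bits of precision per test. We do not know whether any of these factors is necessary. It would also be interesting to extend the method to turn-based stochastic games. There the reduced costs of the two players have opposite signs, so a bound on $x\cdot s^*$ no longer bounds the individual terms.

## References

1. X. Allamigeon, P. Benchimol, S. Gaubert, M. Joswig. Log-barrier interior point methods are not strongly polynomial. *SIAM J. Appl. Algebra Geom.*, 2018.
2. X. Allamigeon, D. Dadush, G. Loho, B. Natura, L. Végh. Interior point methods are not worse than Simplex. arXiv:2206.08810.
3. D. Andersson, P. B. Miltersen. The complexity of solving stochastic games on graphs. *ISAAC*, 2009.
4. J. van den Brand. A deterministic linear program solver in current matrix multiplication time. *SODA*, 2020.
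5. K. Clarkson. Las Vegas algorithms for linear and integer programming when the dimension is small. *J. ACM*, 1995.
6. D. Dadush, Z. K. Koh, B. Natura, N. Olver, L. Végh. Solving classes of linear programs with strongly polynomial straight line complexity in strongly polynomial time. arXiv:2610.26073.
7. L. Eisenberg, T. Noe. Systemic risk in financial systems. *Management Science*, 2001.
8. J. Fearnley. Exponential lower bounds for policy iteration. *ICALP*, 2010.
9. A. Graur, A. Sidford, T.-W. Tu. Randomization for faster exact optimization of discounted Markov decision processes. arXiv:2606.05110.
10. T. D. Hansen, P. B. Miltersen, U. Zwick. Strategy iteration is strongly polynomial for 2-player turn-based stochastic games with a constant discount factor. *J. ACM*, 2013.
11. M. Hoefer, L. Huth, L. Wilhelmi. Fractional claims trades and donations in financial networks. arXiv preprint, February 2025.
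12. A. Karczmarz. Improved strongly polynomial algorithms for deterministic MDPs, 2VPI feasibility, and discounted all-pairs shortest paths. arXiv:2110.15070.
13. M. Littman, T. Dean, L. Kaelbling. On the complexity of solving Markov decision problems. *UAI*, 1995.
14. N. Megiddo. Applying parallel computation algorithms in the design of serial algorithms. *J. ACM*, 1983.
15. OpenAI. Preprint resolving Smale's ninth problem, 2026. Cited as described in [19].
16. J. Orlin. A faster strongly polynomial minimum cost flow algorithm. *Operations Research*, 1993.
17. I. Post, Y. Ye. The simplex method is strongly polynomial for deterministic Markov decision processes. arXiv:1208.5083.
18. M. Puterman. *Markov Decision Processes: Discrete Stochastic Dynamic Programming*. Wiley, 1994.
19. Strongly polynomial linear programming in $O(nm^2+m^{50})$ operations. arXiv:2612.15390.
20. É. Tardos. A strongly polynomial algorithm to solve combinatorial linear programs. *Operations Research*, 1986.
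21. P. Vaidya. An algorithm for linear programming which requires $O(((m+n)n^2+(m+n)^{1.5}n)L)$ arithmetic operations. *Math. Programming*, 1990.
22. S. Vavasis, Y. Ye. A primal-dual interior point method whose running time depends only on the constraint matrix. *Math. Programming*, 1996.
23. A. Veinott. Discrete dynamic programming with sensitive discount optimality criteria. *Ann. Math. Statist.*, 1969.
24. Y. Ye. A new complexity result on solving the Markov decision problem. *Math. Oper. Res.*, 2005.
25. Y. Ye. The simplex and policy-iteration methods are strongly polynomial for the Markov decision problem with a fixed discount rate. *Math. Oper. Res.*, 2011.
26. H. Zhong, Y. Ye. Policy iteration is not polynomial for deterministic Markov decision processes: The price of algorithmic anarchy. arXiv:2609.40147.
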